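\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notion}[theorem]{}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\K}{\mathrm{K}}
\newcommand{\uK}{\underline{\mathrm{K}}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\I}{\widetilde{\mathbb{I}}_2}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\rk}{\mathrm{rk}}
\newcommand{\Oi}{\mathcal{O}_\infty}
\newcommand{\Cs}{${\rm C}^*$}

\begin{document}

\title[Elliott Conjecture for K-pure \Cs-algebras]{Perforation, turbulence and the Elliott Conjecture for K-pure \Cs-algebras of real rank zero}
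\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct continuum many pairwise non-isomorphic unital, separable, nuclear, K-pure \Cs-algebras of real rank zero and stable rank one which share their ordered scaled total K-theory. This disproves the strong form of the Elliott Conjecture proposed by An and Liu. Enlarging the invariant does not help: the algebras belong to a family on which every continuous homotopy invariant functor is constant, and which cannot be classified by countable structures. They are built from simple nuclear algebras of real rank zero and stable rank one whose $\K_0$-groups are torsion free and perforated.
\end{abstract}

\maketitle

\section*{Introduction}

The Elliott Conjecture began with \Cs-algebras of real rank zero and stable rank one \cite{Ell}. For these algebras the traces and ideals can be read from the ordered $\K_0$-group, so it was natural to expect a classification by countable algebraic data.

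For simple nuclear algebras satisfying the UCT, classification is now complete under the hypothesis of $\mathcal Z$-stability; see \cite{STW,EHS}. The examples of Villadsen, R{\o}rdam and Toms \cite{Vi,R,T} show that this hypothesis is not automatic and cannot be dropped. They do not have real rank zero.

For non-simple algebras of real rank zero, each counterexample has led to a larger invariant. The examples of Gong \cite{G} and of Dadarlat and Loring \cite{DL1} led to ordered total K-theory, which Dadarlat and Gong \cite{DG} proved complete for A$\mathcal{HD}$ algebras of real rank zero. An and Liu \cite{AL2} showed that in general the total K-theory of ideals is also needed; it is recorded by the invariants of \cite{AL1,ALL}. An, Eilers, Gong and Liu \cite{AEGL} then showed that the total K-theory of quotients is needed as well.

These last obstructions vanish if $A$ is \emph{K-pure}, that is, if the sequence $0\to\K_*(I)\to\K_*(A)\to\K_*(A/I)\to0$ is pure exact for every ideal $I$. This motivated the following strong form of the Elliott Conjecture.

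\begin{conjecture}[\cite{AL2}]\label{conj}
Separable nuclear {\rm K}-pure \Cs-algebras of real rank zero and stable rank one are classified by $(\uK(A),\uK(A)_+,\Sigma A)_\Lambda$.
\end{conjecture}

We show that it is false, and that this time no countable refinement of the invariant can succeed.

\begin{theorem}\label{A}
There is a Borel family $(E_s)$ of unital, separable, nuclear, {\rm K}-pure \Cs-algebras of real rank zero and stable rank one, satisfying the UCT, such that:

(i) all the $E_s$ have the same ordered scaled total {\rm K}-theory and the same total Cuntz semigroup;

(ii) every continuous homotopy invariant functor takes the same value on all the $E_s$, and likewise on their corresponding ideals and quotients;

(iii) the $E_s$ fall into continuum many isomorphism classes.
\end{theorem}

\begin{theorem}\label{B}
The algebras $E_s$ are not classifiable by countable structures: no Borel assignment of countable structures is a complete isomorphism invariant for them.
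\end{theorem}

Farah, Toms and T\"ornquist \cite{FTT} proved the analogue of Theorem \ref{B} for simple AI algebras by varying the trace simplex. Here the traces, the ideal lattice and all the K-theory stay fixed.

Our algebras are obtained from the example of \cite{DL1} by replacing its matrix ideals with algebras built from the next theorem.

\begin{theorem}\label{C}
Let $M\subset\Z^r$ be a finitely generated monoid with $M-M=\Z^r$ and $M\cap(-M)=\{0\}$, and let $g_1,\dots,g_k\in\Z^r\setminus M$. There are a simple, separable, nuclear \Cs-algebra $B$ of real rank zero and stable rank one, and a homomorphism $\iota:\Z^r\to\K_0(B)$, such that $B$ satisfies the UCT, $\K_0(B)$ is torsion free, $\K_1(B)=0$, and
$$\iota(M)\subset\K_0^+(B),\qquad \iota(g_i)\notin\K_0^+(B)\quad(1\le i\le k).$$
\end{theorem}

Such a $B$ need not be $\mathcal Z$-stable; compare \cite[Problem XXX]{STW}. What we use is perforation together with the absence of torsion. A small class in $\K_0(B)$ may then be divisible by two while its only half is very large. A bounded sequence of such classes vanishes mod $2$ in each factor of a product algebra, but not in the product. Admissibility hypotheses on target algebras, as in \cite{DE2}, are designed to exclude this behaviour. We turn it into an isomorphism invariant.

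The proof of Theorem \ref{C} alternates two operations. Amalgamated free products produce real rank zero and cancellation without changing the order on old $\K_0$-classes. This parallels the algebraic results of Bergman \cite{Be} and Wehrung \cite{W}, and uses Higman's linearization trick. We then return to a subhomogeneous algebra by the cutting argument of Voiculescu \cite{Vo}. A fixed point argument, descended from the nontrivial Hilbert fields of Dixmier and Douady \cite{DD}, shows that finitely many non-positive classes can be kept non-positive.

Section 1 fixes notation and states the results we quote. Section 2 deduces Theorems \ref{A} and \ref{B} from Theorem \ref{C}. Sections 3 and 4 treat the two operations, and Section 5 proves Theorem \ref{C}.

\section{Preliminaries}

\begin{notion}
A projection \emph{over} $A$ is a projection in some $M_n(A)$, and $p\preceq q$ denotes Murray--von Neumann subequivalence. A unital algebra of real rank zero has stable rank one if and only if it has cancellation of projections \cite{BH}. An extension of algebras of real rank zero and stable rank one with zero boundary maps has both properties \cite[Proposition 4]{LR}.

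We use total K-theory with the Dadarlat--Gong order \cite{DG}. For an algebra of stable rank one, an element is positive if its $\K_0$-component is the class of a projection $p$ and it comes from the total K-theory of the ideal generated by $p$.
\end{notion}

\begin{notion}\label{mod2}
Let $\I=\{f\in C([0,1],M_2):f(0),f(1)\in\C1\}$ and $\mathbb I_2=\{f\in\I:f(0)=0\}$. We identify $\K_0(A;\Z_2)$ with $\mathrm{KK}(\mathbb I_2,A)$, as in \cite{DL1,DL2}. The sequence
$$\K_0(A)\xrightarrow{\times2}\K_0(A)\xrightarrow{\ \rho\ }\K_0(A;\Z_2)\longrightarrow\K_1(A)$$
is exact. Here $\rho[p]$ is the class of $f\mapsto f(1)p$, and the last map evaluates on the generator of $\K_1(\mathbb I_2)=\Z_2$.
\end{notion}

\begin{notion}
A completely positive contraction $\theta:A\to A'$ is \emph{$(F,\varepsilon)$-multiplicative} if $\|\theta(ab)-\theta(a)\theta(b)\|<\varepsilon$ for $a,b\in F$. If $p$ is a projection over $A$ and $\theta$ is sufficiently multiplicative, then $\theta(p)$ is close to a projection, whose class we denote by $\theta_\#[p]$. When $\K_0(A)$ is finitely generated, sufficiently multiplicative maps induce homomorphisms $\theta_\#$ on $\K_0(A)$ which are given by this rule on any prescribed finite set of projections.
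\end{notion}

The following form of the stable uniqueness theorem is obtained by applying \cite[Theorem 3.8]{DE1} to a block diagonal absorbing representation; see also \cite{L}.

\begin{theorem}\label{SU}
Let $N$ be separable, nuclear and residually finite dimensional, and let $\Omega$ be unital. Suppose that $\varphi,\psi:N\to M_n(\Omega)$ are homomorphisms with the same {\rm KK}-class. For every finite $F\subset N$ and $\varepsilon>0$ there are a homomorphism $\sigma:N\to M_m(\C)$ and a unitary $v\in M_{n+m}(\Omega)$ with
$$\|v(\varphi\oplus\sigma)(a)v^*-(\psi\oplus\sigma)(a)\|<\varepsilon,\qquad a\in F.$$
\end{theorem}

\begin{theorem}[\cite{D}]\label{LU}
A separable nuclear \Cs-algebra satisfies the UCT if each of its finite subsets can be approximated arbitrarily well in a subalgebra satisfying the UCT.
\end{theorem}

\begin{theorem}[{\cite[Chapter 3]{Hj}}]\label{Hj}
The translation action of $c_0$ on $\R^\N$ is turbulent. Hence a Borel assignment of countable structures to the points of $\R^\N$ which is constant up to isomorphism on each coset of $c_0$ is constant up to isomorphism on a comeagre set.
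\end{theorem}

\section{Counterexample}

In this section we assume Theorem \ref{C}.

\begin{notion}[The ideals]
Fix $n\ge0$. Consider the free abelian group on $u,\beta_1,\dots,\beta_{4^n}$, and put $y_s=\beta_1+\dots+\beta_s$ for $0\le s\le4^n$. Let $M$ be the monoid generated by the elements $u\pm\beta_i$ and $u\pm2y_s$. If $ku+\sum k_i\beta_i\in M$, then at most $k$ of the $k_i$ are odd. So $(s-1)u+y_s\notin M$ for $s\geq1$.

Theorem \ref{C} gives an algebra $B_n$ and classes in $\K_0(B_n)$, denoted by the same letters, with
\begin{equation}\label{order}
u\pm\beta_i\ge0,\qquad u\pm2y_s\ge0,\qquad s=\min\{k\ge0:ku+y_s\ge0\}.
\end{equation}
In particular $u>0$. Passing to a corner of a matrix algebra, we may assume that $B_n$ is unital and $[1]=u$.

Let $U_0=\C$, and let $U_{n+1}$ be the unitization of $U_n\otimes\mathcal K$. Put
$$\overline C_n=M_{3^n}\otimes M_8(B_n),\qquad C_n=\overline C_n\otimes U_n.$$
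The factor $U_n$ only serves as a label. The nonzero ideals of $C_n$ form a chain with $n+1$ members, so the $C_n$ are prime and pairwise non-isomorphic, and $\overline C_n$ is the only simple quotient of $C_n$. Each $C_n$ has real rank zero and stable rank one. It is K-pure, because its ideals and quotients have zero $\K_1$ and torsion free $\K_0$.
\end{notion}

\begin{notion}[The algebras $E_s$]
Let $(t_n)$ be dense in $(0,1)$. Put $A_n=M_{3^n}(\I)$ and define $\nu_n:A_n\to A_{n+1}$ by $\nu_n(f)=f\oplus f(t_n)$, where $f(t_n)$ is regarded as a scalar matrix of size $2\cdot3^n$. As in \cite{DL1}, the limit $A$ is simple, of real rank zero and stable rank one, with $\K_0(A)=\Z[1/3]$. The inclusion $\mathbb I_2\subset A_0\subset A$ is an isomorphism on $\K_1$.

For $0\le s\le4^n$ choose a projection $e_{n,s}\in M_8(B_n)$ of class $4u+2y_s$, and define
$$\alpha_{n,s}:\I\to M_8(B_n),\qquad \alpha_{n,s}(f)=f(0)(1-e_{n,s})+f(1)e_{n,s}.$$
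We also write $\alpha_{n,s}$ for the induced unital map $A_n\to\overline C_n\subset C_n$. For an integer sequence $s=(s_n)$ with $0\le s_n\le4^n$, let
$$E_s=\varinjlim\,(A_n\oplus C_0\oplus\dots\oplus C_{n-1}),\qquad (f,c)\mapsto(\nu_n(f),c,\alpha_{n,s_n}(f)).$$
There is an extension
$$0\to\textstyle\bigoplus C_n\to E_s\to A\to0$$
with Busby invariant $\tau_s(f)=(\alpha_{n,s_n}\nu_{k,n}(f))_{n\ge k}$ for $f\in A_k$, where $\nu_{k,n}:A_k\to A_n$ is the connecting map. Since $A$ is simple, $E_s$ is the preimage of $\tau_s(A)$ in $\prod C_n$. This description provides generators whose polynomials have norms depending in a Borel way on $s$. So the family is Borel in the sense of \cite{FTT}.

The ideal is an increasing union of direct summands, so the extension is K-pure. Hence $E_s$ has real rank zero and stable rank one. It is K-pure, being a K-pure extension of K-pure algebras \cite[Section 3]{AL2}. It is also nuclear and satisfies the UCT.

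For $a\in\K_0^+(B_n)$, let $\ev_t\otimes a$ denote the map $f\mapsto f(t)\otimes p$ on $\I$, where $[p]=a$. Thus $\ev_0\otimes a$ and $\ev_1\otimes a$ are the scalar evaluations with multiplicity $2a$. Up to unitary equivalence, $\alpha_{n,s}\nu_{k,n}$ is the $3^k\times3^k$ amplification of
\begin{equation}\label{comp}
\alpha_{n,s}\oplus\bigoplus_{j=k}^{n-1}\ev_{t_j}\otimes(8\cdot3^{n-j-1}u).
\end{equation}
\end{notion}

\begin{lemma}\label{homotopy}
For fixed $n$, all the maps $\alpha_{n,s}$ are homotopic.
\end{lemma}
\begin{proof}
For $s<4^n$ we have $[1-e_{n,s}]-2(u+\beta_{s+1})=2u-2y_{s+1}\ge0$. So $\alpha_{n,s}$ has a summand $\ev_0\otimes(u+\beta_{s+1})$. Move this evaluation from $0$ to $1$. The multiplicity of $f(1)$ becomes $6u+2y_{s+1}$. Now move a summand $\ev_1\otimes u$ back to $0$. The result is unitarily equivalent to $\alpha_{n,s+1}$. The unitary group of $M_8(B_n)$ is connected, since $B_n$ has stable rank one and zero $\K_1$.
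\end{proof}

\begin{proposition}\label{noniso}
If $E_s\cong E_{s'}$, then $\sup_n3^{-n}|s_n-s_n'|<\infty$.
\end{proposition}
\begin{proof}
The minimal central projections of $E_s$ are the units of the $C_n$. An isomorphism therefore restricts to an automorphism of each $C_n$, and is the product of these restrictions. It induces automorphisms $\Psi_n$ of $\overline C_n$, and so an automorphism $\Psi$ of $\mathcal C=\prod\overline C_n/\bigoplus\overline C_n$. Let $\overline\tau_s:A\to\mathcal C$ be induced by $\tau_s$. Then $\Psi\overline\tau_s=\overline\tau_{s'}\psi$ for an automorphism $\psi$ of $A$.

We compute the image of $\K_0(A;\Z_2)$ under $\overline\tau_s$. By \ref{mod2}, this group is generated by $\rho[1]$ and the class of the inclusion of $\mathbb I_2$. The first is sent to zero, since $[1_{\mathcal C}]$ is divisible by $2$. For the second, take $k=0$ in \eqref{comp} and replace $t_j$ by $\lambda t_j$, $0\le\lambda\le1$. These homotopies are equicontinuous in $n$. So $\overline\tau_s|_{\mathbb I_2}$ is homotopic to $f\mapsto f(1)e_s$, where $e_s\in\mathcal C$ is represented by projections of class $4u+2y_{s_n}$. The image is therefore $\{0,\rho[e_s]\}$.

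It follows that $\Psi_*[e_s]-[e_{s'}]=2([p]-[q])$ for projections $p,q$ over $\mathcal C$. Lift these projections and a partial isometry witnessing the equality. We obtain an integer $K$ such that, for all large $n$,
$$\Psi_{n*}(4u+2y_{s_n})-(4u+2y_{s_n'})=2z_n,\qquad -3^nKu\le z_n\le3^nKu.$$
Since $\K_0(B_n)$ is torsion free, $\Psi_{n*}u=u$ and $\Psi_{n*}y_{s_n}-y_{s'_n}=z_n$. As $\Psi_{n*}$ is an order automorphism, the last formula in \eqref{order} gives $|s_n-s_n'|\le3^nK$.
\end{proof}

\begin{proposition}\label{iso}
If $3^{-n}|s_n-s_n'|\to0$, then $E_s\cong E_{s'}$.
\end{proposition}
\begin{proof}
For each $n$ put $d=|s_n-s_n'|$, $a'=du$ and $a=du+y_{s_n}-y_{s'_n}$. By \eqref{order}, $0\le a\le2du$. Comparing multiplicities gives a unitary equivalence
\begin{equation}\label{swap}
\alpha_{n,s_n}\oplus(\ev_0\otimes a)\oplus(\ev_1\otimes a')\sim\alpha_{n,s'_n}\oplus(\ev_1\otimes a)\oplus(\ev_0\otimes a').
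\end{equation}

Fix $k$, a finite set $F\subset A_k$ and $\varepsilon>0$. Choose $x_1<\dots<x_l$ among the $t_j$, $j\ge k$, so that the elements of $F$ vary by less than $\varepsilon$ between consecutive points of $0,x_1,\dots,x_l,1$. Put $\sigma=\bigoplus_{i\le l}\ev_{x_i}$ and $\sigma'=\bigoplus_{i<l}\ev_{x_i}$. After a permutation of summands, each of $\ev_0\oplus\sigma'$ and $\ev_1\oplus\sigma'$ is within $\varepsilon$ of $\sigma$ on $F$.

Add $\sigma'\otimes(a+a')$ to both sides of \eqref{swap}. We see that $\alpha_{n,s_n}$ and $\alpha_{n,s_n'}$ become unitarily equivalent to within $2\varepsilon$ on $F$ after adding $\sigma\otimes(a+a')$. Since $a+a'\le3du$ and $3^{-n}d\to0$, this summand is contained in the sum of point evaluations in \eqref{comp} for all large $n$.

A diagonal argument now gives a unitary $v\in\prod C_n$ which conjugates $\tau_s$ to $\tau_{s'}$. Then $vE_sv^*=E_{s'}$.
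\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
By Lemma \ref{homotopy}, the systems defining the $E_s$ have the same algebras and homotopic connecting maps. So every continuous homotopy invariant functor has the same value on all the $E_s$. This identifies their ordered scaled $\K_0$-groups, and hence their ideal lattices.

An ideal $J$ is the limit of the ideals $J_n$ generated at stage $n$ by the projections whose classes land in $\K_0(J)$. The $J_n$ do not depend on $s$, and every map in our homotopies sends $J_n$ into $J_{n+1}$. So the identifications extend to ideals and quotients, compatibly with the natural maps. This proves (ii), and shows that the Dadarlat--Gong orders agree. The total Cuntz semigroups then agree by \cite[Theorem 5.10]{AL1}, which gives (i).

For (iii), apply Proposition \ref{noniso} to the sequences $s_n=\lfloor\lambda^n\rfloor$, $3<\lambda\le4$.
\end{proof}

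\begin{proof}[Proof of Theorem \ref{B}]
For $r\in\R^\N$ put $s_n(r)=\min\{\lfloor3^n|r_n|\rfloor,4^n\}$. By Proposition \ref{iso}, the isomorphism class of $E_{s(r)}$ depends only on $r+c_0$. For fixed $s$ and $K$, the set
$$\{r:|s_n(r)-s_n|\le3^nK\text{ for all }n\}$$
is nowhere dense, since $4^n/3^n\to\infty$. By Proposition \ref{noniso}, each isomorphism class is therefore attained on a meagre set of $r$. Theorem \ref{Hj} completes the proof.
\end{proof}

\section{Free products and ordered K-theory}

In this section we map an algebra to one of real rank zero and stable rank one while controlling the order on $\K_0$. All free products are full.

\begin{lemma}\label{linear}
Let $C$ be a common unital subalgebra of unital \Cs-algebras $A$ and $D$, and suppose that $x\in\K_0(A)$ becomes positive in $\K_0(A*_CD)$. Then there are integers $t,l$, a self-adjoint $c\in M_t(C)$, and a projection $e_D\in M_t(D)$ equivalent to $1_l$, such that $e_Dce_D\ge e_D$ and
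$$x\ge[e]-l[1]\quad\text{in }\K_0(A)$$
for every projection $e\in M_t(A)$ with $ece\ge0$.
\end{lemma}
\begin{proof}
Write $x=[q]-[p]$ with $p,q\in M_n(A)$ and $p\preceq q$ over $A*_CD$. Approximating a partial isometry, we find a matrix $v$ over the algebra generated by $A$ and $D$ such that $qv$ is injective on the range of $p$ in every representation. Factor $v=b_1a_1b_2\cdots a_{k-1}b_k$, with rectangular matrices $a_i$ over $A$ and $b_i$ over $D$.

Consider tuples $(\zeta_1,\eta_1,\dots,\zeta_k,\eta_k)$ of columns of vectors. Let $t$ be their total length and $l$ the total length of the $\eta_i$. In every representation, the solutions of
$$\zeta_i=b_i\eta_i\quad(i\le k)$$
form the range of a fixed projection $e_D\in M_t(D)$ equivalent to $1_l$. Similarly, the solutions of
$$q\zeta_1=0,\qquad\eta_i=a_i\zeta_{i+1}\quad(i<k),\qquad\eta_k=p\eta_k$$
form the range of a projection $e_A\in M_t(A)$ with $[e_A]=(t-l)[1]-x$. A common solution has $qv\eta_k=0$, and so is zero. Hence no state of $M_t(A*_CD)$ takes the value $1$ on both $e_A$ and $e_D$.

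States of $M_t(A)$ and $M_t(D)$ which agree on $M_t(C)$ have a common extension. Indeed, glue their GNS spaces along the GNS space of the restriction. Each of the two complements is an $M_t(C)$-module; extend it to a module over the algebra which does not yet act on it, and repeat with the new complements. Both algebras act on the resulting direct sum.

Thus the states of $M_t(A)$ with value $1$ on $e_A$, and those of $M_t(D)$ with value $1$ on $e_D$, restrict to disjoint compact convex sets of states of $M_t(C)$. By the Hahn--Banach theorem there is a self-adjoint $c\in M_t(C)$ with $e_Dce_D\ge e_D$ and $e_Ace_A\le-e_A$.

If $ece\ge0$, no state has value $1$ on both $e$ and $e_A$. So $e_A(1-e)e_A$ is invertible in its corner, and $e_A\preceq1_t-e$. This is the required inequality.
\end{proof}

\begin{proposition}\label{free}
Let $N$ be unital and separable, and let $R$ be a subgroup of $\K_0(N)$. There is a unital homomorphism $j$ from $N$ to a separable algebra $\Omega$ of real rank zero and stable rank one such that every corner of every $M_n(\Omega)$ has connected unitary group, and
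$$j_*(R)=0,\qquad j_*^{-1}(\K_0^+(\Omega))=\K_0^+(N)+R.$$
\end{proposition}
\begin{proof}
We describe two operations $A\to A'$ on unital separable algebras. Note that an amalgam $M_n(A)*_CD$ has the form $M_n(A')$, and so gives a unital map $A\to A'$.

(a) \emph{Given projections $p,q$ over $A$, we can make them equivalent over $A'$, so that only classes in $\K_0^+(A)+\Z([p]-[q])$ become positive.}

If $p=0$, divide by the ideal generated by $q$. A subequivalence in the quotient lifts after adding finitely many copies of $q$ to the larger side. The case $q=0$ is symmetric.

Otherwise we may assume that $p$, $q$ and $r=1-p-q$ are nonzero orthogonal projections in $M_n(A)$. Amalgamate over their span $C\cong\C^3$ with $D=M_2\oplus\C$. In Lemma \ref{linear}, let $e$ be the spectral projection of $c$ for $(0,\infty)$. Then $[e]=n_1[p]+n_2[q]+n_3[r]$, where $n_1+n_2\ge2l$ and $n_3\ge l$ because $e_Dce_D\ge e_D$. This proves (a).

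(b) \emph{Given a normal $a\in M_n(A)$ whose spectrum $Y$ lies in $\R$ or in $\mathbb T\cup\{0\}$, we can put $a$ in a commutative AF subalgebra of $M_n(A')$, so that no new class becomes positive.}

Take $C=C(Y)$ and $D=C(K)$, where $K$ is a Cantor set mapping onto $Y$. For $c$ as in Lemma \ref{linear} and $y\in Y$, let $V_y$ be the set of complex $t\times l$ matrices $w$ with $w^*c(y)w$ positive definite. This set is nonempty. It is path connected, since it deforms onto the set of injections into the positive spectral subspace. Membership is an open condition in $(y,w)$.

Cover $Y$ by finitely many closed arcs, meeting only at end points, on each of which a constant $w$ works. Join these choices near the end points. The span of the resulting continuous frame is a projection $e\in M_t(C)$ with $ece\ge0$ and $[e]=l[1]$. This proves (b).

Now form an inductive system starting at $N$. Use (a) for generators of $R$ and for pairs of projections with equal classes. Use (b) for self-adjoint elements and for unitaries in corners. By separability, countably many operations deal with dense sets of such data from all stages. The limit $\Omega$ has real rank zero, cancellation and connected unitary groups, and the order is as stated.
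\end{proof}

\section{Construction: subhomogeneous models}

The algebra $\Omega$ need not be nuclear. In this section we transfer a non-positive class from it to a subhomogeneous algebra.

\begin{lemma}\label{fixed}
Let $P,Q$ be projections in a unital \Cs-algebra $S$ with $P\not\preceq Q$. Let $X$ be the space of states $\omega$ with $\omega(P)=1$. Let $\mathcal H$ be the Hilbert $C(X)$-module obtained from $C(X,S)$ and the inner product $\langle a,b\rangle(\omega)=\omega(a(\omega)^*b(\omega))$. Suppose that $L$ is a Hilbert $C(X)$-module and that
$$Z:C(X)\oplus L\to Q\mathcal H\oplus L$$
is a compact perturbation of $0\oplus1_L$. Then the fibre maps $Z_\omega$ are not uniformly bounded below.
\end{lemma}
\begin{proof}
Let $\xi=P\xi\in\mathcal H$ be the class of $1$. After a small norm perturbation,
$$Z(\lambda,\eta)=\Big(\sum_{i=0}^kw_ia_i\xi,\ \eta+\sum_{i=0}^kw_ir_i\Big),\qquad w_0=\lambda,\quad w_i=\langle r_i',\eta\rangle\ \ (i\ge1),$$
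where $a_i\in C(X,QSP)$ and $r_i,r_i'\in L$.

For a unit vector $w\in\C^{k+1}$ put $a(\omega,w)=\sum w_ia_i(\omega)$. Since $P\not\preceq Q$, the element $|a(\omega,w)|^2$ is not invertible in $PSP$, so some state in $X$ annihilates it. Fix $\delta>0$. A partition of unity gives $\omega_0,\dots,\omega_d\in X$ and a continuous map $\mu$ from $X\times\C P^k$ to the $d$-simplex $\Delta$ with
$$\sum_m\mu_m(\omega,[w])\,\omega_m(|a(\omega,w)|^2)<\delta.$$
For $t\in\Delta$ put $\omega_t=\sum t_m\omega_m$. We claim that some $(t,[w])$ solves
\begin{equation}\label{system}
t-\mu(\omega_t,[w])=0,\qquad w_i+\sum_{j=0}^k\langle r_i',r_j\rangle(\omega_t)w_j=0\quad(1\le i\le k).
\end{equation}

Place $\Delta$ in the interior of a ball $V\subset\R^d$, and extend $t\mapsto\omega_t$ to $V$ by a retraction. The left sides of \eqref{system} form a section of $\R^d\oplus\mathcal O(1)^k$ over $V\times\C P^k$. Fix $t^0\in\Delta$. The linear homotopy from this section to $(t-t^0,w_1,\dots,w_k)$ has no zero on the boundary. The latter section has exactly one zero, which is transversal. Invariance of the mod $2$ intersection number proves the claim.

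For such a solution, let $\omega=\omega_t$ and $\eta=-\sum_jw_jr_j(\omega)\in L_\omega$. Then $\langle r_i'(\omega),\eta\rangle=w_i$. Hence
$$\|(w_0,\eta)\|^2\ge\Big(1+\sum\|r_i'\|^2\Big)^{-1},\qquad\|Z_\omega(w_0,\eta)\|^2=\omega(|a(\omega,w)|^2)<\delta.\qedhere$$
\end{proof}

\begin{definition}
A \emph{block} is a separable unital subhomogeneous \Cs-algebra $N$ with a surjection $\partial_N$ onto a finite dimensional algebra which induces an isomorphism on $\K_*$.
\end{definition}

\begin{notion}\label{paths}
Let $\Omega$ be separable and unital, and let $e\in\Omega$ be a full projection. Let $D_0,D_1\subset\Omega$ be finite dimensional subalgebras with units $1-e$ and $1$. Put
$$T=\{y\in C([0,1],\Omega):y(0)\in e\Omega e\oplus D_0,\ y(1)\in D_1\},$$
and define $\partial:T\to D_0\oplus D_1$ by $\partial y=((1-e)y(0),y(1))$.
\end{notion}

\begin{proposition}\label{transfer}
Let $p,q\in M_n(T)$ be projections such that $[eq(0)]-[ep(0)]\notin\K_0^+(\Omega)$. For every finite $F\subset T$ and $\varepsilon>0$ there are a block $N$, with $\partial_N:N\to D_0\oplus D_1$, and a unital completely positive $(F,\varepsilon)$-multiplicative map $\theta:T\to N$ such that
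$$\partial_N\theta=\partial,\qquad\theta_\#[q]-\theta_\#[p]\notin\K_0^+(N).$$
\end{proposition}
\begin{proof}
Put $P=ep(0)+(1-e)q(0)$ and $Q=q(0)$. By assumption $P\not\preceq Q$ in $M_n(\Omega)$. Let $X$, $\mathcal H$ and $\xi$ be as in Lemma \ref{fixed}. Then $\mathcal H=H^n$, where $H$ is a Hilbert $C(X)$-module on which $\Omega$ acts. Choose a unitary $U\in C([0,1],M_n(\Omega))$ with $q=UQU^*$.

\emph{Step 1: the map.} The algebra $\mathcal K(H)$ has an approximate unit of finite rank positive contractions which is quasicentral for $\Omega$. Averaging over a finite group of unitaries generating $\C e\oplus D_0$, we make it commute with $e$ and $D_0$. Let $f$ be a late member of it.

On the $C_0(X\times(0,1])$-module $\widehat H=C_0((0,1],H)$ put $h=1-\tau f$, where $\tau$ is the coordinate on $(0,1]$. For $J\ge2$ define $k_0,\dots,k_J\ge0$ on $[0,1]$ by
$$k_i(t)^2=\big(1-|J(2t-1)_+-i|\big)_+.$$
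Then $\sum k_i^2=1$, $k_0=1$ on $[0,1/2]$, and $k_i(1)=0$ for $i<J$. Define a unital completely positive map
$$\Theta:C([0,1],\Omega)\to\mathcal L(\widehat H),\qquad\Theta(y)=\sum_{i=0}^Jk_i(h)\,y(i/J)\,k_i(h).$$
Only neighbouring $k_i$ overlap, and $h$ almost commutes with any given elements of $\Omega$. So by choosing first $J$ and then $f$, we make $\Theta$ as multiplicative as we wish on any given finite set.

\emph{Step 2: the block.} Consider the closed submodules
$$H_0=\overline{f\widehat H},\qquad H_1=\overline{D_1H_0},\qquad H'=\overline{eH_0+(h-1/4)_+H_1}\subset H_1,$$
where closed linear spans are meant. The fibres of $H_1$ have bounded dimension. Since $e$ is full and $X$ is compact, all fibres of $eH_0$ are nonzero when $f$ is late enough. So $\mathcal K(H')$ is subhomogeneous and Morita equivalent to the cone $C_0(X\times(0,1])$. In particular its K-theory vanishes. Recall that $\mathcal K(H')$ consists of those $a\in\mathcal K(\widehat H)$ for which $a$ and $a^*$ have range in $H'$.

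For $(d_0,d_1)\in D_0\oplus D_1$ put
$$\Lambda(d_0,d_1)=k_0(h)^2d_0+k_J(h)d_1k_J(h).$$
This operator preserves $H'$. Indeed, the first term kills $eH_0$, commutes with $h$ and has range in $H_0$, while the second maps $H_1$ into $(h-1/4)_+H_1$.

For $y\in T$, the difference $\Theta(y)-\Lambda(\partial y)$ is the sum of $k_0(h)ey(0)k_0(h)$ and the terms with $0<i<J$. All of these lie in $\mathcal K(H')$. So do
$$(k_0^2-k_0^4)(h)d_0\qquad\text{and}\qquad k_J(h)d_1(1-k_J(h)^2)d_1'k_J(h).$$
As $k_0k_J=0$, the restriction of $\Lambda$ to $H'$ is a unital homomorphism modulo $\mathcal K(H')$. Therefore
$$N=\{(a,d)\in\mathcal L(H')\oplus(D_0\oplus D_1):a-\Lambda(d)|_{H'}\in\mathcal K(H')\}$$
is a block with $\partial_N(a,d)=d$. Put $\theta(y)=(\Theta(y)|_{H'},\partial y)$.

\emph{Step 3: the class is not positive.} Let $\hat p,\hat q\in M_n(N)$ be projections close to $\theta(p),\theta(q)$, and suppose that $[\hat p]\le[\hat q]$. Then there are $m$ and $v\in M_{n+m}(N)$ with $v^*v=\hat p\oplus1_m$ and $vv^*\le\hat q\oplus1_m$.

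In the finite dimensional quotient, $v(0\oplus1_m)$ and $0\oplus1_m$ differ by a unitary of the corner given by $\hat q\oplus1_m$. This unitary is an exponential, so it lifts. We may thus assume that $v(0\oplus1_m)-(0\oplus1_m)$ has entries in $\mathcal K(H')$.

Restrict everything to $\tau=1$, and put $L=(H')^m$ and
$$\xi_1=fe\xi,\qquad\xi_2=(1-4h)_+(1-e)\xi,\qquad W=Q\Theta(U)^*.$$
Then $\xi_1$ belongs to $(H')^n$ and $\xi_2$ is orthogonal to it. Since $P\xi=\xi$, we have $p(0)e\xi=e\xi$ and $q(0)(1-e)\xi=(1-e)\xi$. Hence, with errors which can be made arbitrarily small in Step 1,
$$\hat p\xi_1\approx e\xi,\qquad\Theta(q)\xi_2\approx\xi_2\approx(1-e)\xi,\qquad W^*W\approx\Theta(q).$$
Define $Z:C(X)\oplus L\to Q\mathcal H\oplus L$ by
$$Z(\lambda,\eta)=(W\oplus1_L)\big(v(\hat p\xi_1\lambda\oplus\eta)+(\xi_2\lambda\oplus0)\big).$$

In each fibre the two vectors in the bracket are orthogonal, and $v$ is isometric on its argument. So their sum has almost the norm of $(\lambda,\eta)$. It is almost fixed by $\Theta(q)\oplus1_L$, and so $W\oplus1_L$ almost preserves its norm. These errors do not depend on $v$ or $m$. Thus every $Z_\omega$ is bounded below by $1/2$. But $Z$ is a compact perturbation of $0\oplus1_L$, which contradicts Lemma \ref{fixed}.
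\end{proof}

\section{Construction: the simple algebras}

\begin{notion}
Let $N$ be a block. A finite dimensional representation $\pi$ gives a rank functional $\rk_\pi:\K_0(N)\to\Z$, and these functionals generate $\mathrm{Hom}(\K_0(N),\Z)$. Given a subgroup $R\subset\K_0(N)$, call $\pi$ \emph{null} if $\rk_\pi(R)=0$. Call $R$ \emph{admissible} if $\K_0(N)/R$ is torsion free and every finite dimensional representation is contained in a null one.
\end{notion}

\begin{lemma}\label{ag}
Let $R$ be admissible and let $j:N\to\Omega$ be a unital homomorphism with $j_*(R)=0$. For every finite $F\subset N$ and $\delta>0$ there are finite dimensional algebras $D_0\subset M_l(\Omega)$ and $D_1\subset M_{l+1}(\Omega)$, with $1_{D_1}=1_\Omega\oplus1_{D_0}$, and unital homomorphisms $\alpha:N\to D_0$, $\gamma:N\to D_1$, such that
$$\|j(a)\oplus\alpha(a)-\gamma(a)\|<\delta,\qquad a\in F,$$
and $R$ has zero image in $\K_0(D_0)$ and $\K_0(D_1)$.
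\end{lemma}
\begin{proof}
Suppose that $\rk_\pi-\rk_{\pi'}$ vanishes on $R$. If $\pi'\oplus\sigma$ is null, then so is $\pi\oplus\sigma$. Hence null representations generate the dual of the free group $\K_0(N)/R$, and
$$j_*=\sum_i\rk_{\pi_i}(\cdot)\,([q_i]-[p_i])$$
with $\pi_i$ null and $p_i,q_i$ projections over $\Omega$.

Since $\K_0(N)$ is free and $\K_1(N)=0$, the UCT shows that $j\oplus\bigoplus\pi_i\otimes p_i$ and $\bigoplus\pi_i\otimes q_i$ have the same KK-class. Apply Theorem \ref{SU}, and enlarge its $\sigma$ to a null representation. Let $\alpha=\bigoplus\pi_i\otimes p_i\oplus\sigma$, and let $\gamma$ be the resulting conjugate of $\bigoplus\pi_i\otimes q_i\oplus\sigma$. A small further conjugation matches the units. For $D_0$ and $D_1$ take one full matrix algebra for each of these summands.
\end{proof}

\begin{proposition}\label{step}
Let $N$ be a block, let $R$ be admissible, and let $g_1,\dots,g_k\in\K_0(N)$ lie outside $\K_0^+(N)+R$. Given $x\in N$, a finite $F\subset N$ and $\varepsilon>0$, there are a block $N'$ and a unital completely positive $(F,\varepsilon)$-multiplicative map $\theta:N\to N'$ such that:

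(i) $\theta_\#(R)=0$, and no $\theta_\#(g_i)$ is positive;

(ii) $\theta(x)$ is within $\varepsilon$ of an invertible element, which is self-adjoint if $x$ is;

(iii) $\|\theta(a)\|>\|a\|-\varepsilon$ for $a\in F$.
\end{proposition}
\begin{proof}
Take $j:N\to\Omega$ from Proposition \ref{free}. Apply Lemma \ref{ag} to a large finite set containing $x$ and a small $\delta$. Let $\Omega'$ be the corner of $M_{l+1}(\Omega)$ given by $1_{D_1}$. The projection $e=1_\Omega$ is full in $\Omega'$. Put $b=\gamma(x)$. There is an invertible $y\in e\Omega'e\oplus D_0$ with $\|y-b\|<\delta$, self-adjoint if $x$ is.

We first join $y$ to an element of $D_1$ through invertibles within $10\delta$ of $b$, which are self-adjoint if $x$ is. In doing so we allow a common summand to be added to $\alpha$ and $\gamma$. If $x$ is not self-adjoint, we multiply $b$ and $y$ by a unitary of $D_1$ to make $b\geq0$, and undo this at the end.

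Let $z\in D_1$ be the spectral projection of $b$ for $[-2\delta,2\delta]$, and write $y=(y_{ij})$ with respect to $1-z$ and $z$. Then $\|y_{11}^{-1}\|\le1/\delta$. The Schur complement $c=y_{22}-y_{21}y_{11}^{-1}y_{12}$ is invertible in $z\Omega'z$ and has norm at most $4\delta$. Move $y_{11}$ linearly to $b(1-z)$ and $y_{12},y_{21}$ linearly to $0$, adjusting $y_{22}$ to keep $c$ fixed. Then move $c$ linearly to $\delta w$, where $w=c|c|^{-1}$. We arrive at $b(1-z)+\delta w$.

If $x$ is not self-adjoint, we finish by joining $w$ to $z$ in the unitary group of $z\Omega'z$. If $z=0$, there is nothing more to do. Otherwise $w$ is a symmetry, and we use a rotation as in \cite{Cu}. Choose an irreducible $\pi:D_1\to M_d$ with $\pi(z)\ne0$, and a rank one projection $r\le\pi(z)$. Add the summand $\pi\gamma\otimes z$ to $\alpha$ and $\gamma$. Add $M_d\otimes z$ to $D_0$, add $M_d\otimes{\rm C}^*(w)$ to $D_1$, and enlarge $\Omega'$ accordingly. The conclusions of Lemma \ref{ag} persist. Extend the path already constructed by the constant $\pi(b(1-z)+\delta z)\otimes z$. Finally rotate
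$$\delta w\oplus\delta(r\otimes z)\qquad\text{to}\qquad\delta z\oplus\delta(r\otimes w).$$
The path now ends in $D_1$.

Form $T$ from $\Omega',e,D_0,D_1$ as in \ref{paths}. The formula
$$\Phi(a)(t)=(1-t)\,(j(a)\oplus\alpha(a))+t\,\gamma(a)$$
defines a unital completely positive map $\Phi:N\to T$, as multiplicative as we wish. Our path is an invertible element of $T$ within $11\delta$ of $\Phi(x)$. Moreover, $e\Phi(a)(0)=j(a)$ and $\partial\Phi=(\alpha,\gamma)$.

Since $j_*(g_i)$ is not positive, Proposition \ref{transfer} applies to $\Phi_\#(g_i)$ and gives $\theta_i:T\to N_i'$. Take $\theta_i$ multiplicative enough to send our path to an invertible element. Choose a unital null representation $\sigma:N\to M_m$ which almost preserves the norms on $F$. Put
$$\theta=\theta_1\Phi\oplus\dots\oplus\theta_k\Phi\oplus\sigma:\ N\to N_1'\oplus\dots\oplus N_k'\oplus M_m.$$
We have $\theta_\#(R)=0$, because $\partial_{N_i'}\theta_i\Phi=(\alpha,\gamma)$ and $\partial_{N_i'}$ is injective on $\K_0$. The other assertions hold by construction.
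\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
We construct a generalized inductive system in the sense of \cite{BK}. It consists of blocks $N_n$ and completely positive contractions $\theta_n:N_n\to N_{n+1}$. We also construct homomorphisms $\iota_n:\Z^r\to\K_0(N_n)$ with $\iota_{n+1}=\theta_{n\#}\iota_n$, such that $\iota_n$ is positive on $M$ and no $\iota_n(g_i)$ is positive.

A list of $m$ nonzero generators of $M$ gives a surjection $\K_0(\C^m)\to\Z^r$. Its kernel is admissible, since some integer functional on $\Z^r$ is strictly positive on these generators. Proposition \ref{step}, applied to lifts of the $g_i$, gives $N_1$ and $\iota_1$.

Choose countable dense sets $S_n\subset N_n$ whose self-adjoint elements are dense in the self-adjoint part. For $a\in N_l$, write $a_n$ for its image in $N_n$, $n\ge l$, and $a_\infty$ for the class of $(a_n)$ in $\prod N_n/\bigoplus N_n$.

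Each $\theta_n$ below can be taken as multiplicative and as isometric as we wish on any finite set. We use growing finite sets and summable errors. Then the closure $B$ of the set of all $a_\infty$ is a separable \Cs-algebra. At each stage we can also \emph{retain} finitely many approximate relations among matrices over the unitization, and the non-vanishing of finitely many elements. This means that they persist, with a prescribed small error, at all later stages and in $B$.

Each of the following countably many tasks is carried out at infinitely many stages $n$, with tolerance $2^{-n}$.

\emph{Task 1, for $a\in\bigcup S_l$ and $0\ne\lambda\in\mathbb Q(i)$.} Apply Proposition \ref{step} with $R=0$ and $x=a_n+\lambda1$. Retain the invertible approximant and its inverse.

\emph{Task 2, for $a\in\bigcup S_l$.} Suppose that $a_n$ is within $1/4$ of a nonzero projection $p\in N_n$; if not, take $\theta_n=\mathrm{id}$. Choose $\pi$ with $\pi(p)\ne0$, and then $K$ so large that $d=K[p]-[1]$ satisfies
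$$\rk_\pi(d)>\max\{0,\rk_\pi(\iota_n(g_1)),\dots,\rk_\pi(\iota_n(g_k))\}.$$
The subgroup $R=\Z(d,-1)$ of $\K_0(N_n\oplus\C)$ is admissible: any representation becomes null after adding copies of $\pi$ and of the character of $\C$. If $(\iota_n(g_i),0)$ were positive modulo $R$, then $\iota_n(g_i)\ge td$ for some integer $t\ge0$. This is false for $t=0$, and $\rk_\pi$ excludes $t\ge1$. Apply Proposition \ref{step} to $N_n\oplus\C$, and let $\theta_n$ be the restriction to $N_n$. Retain the inequality $K\theta_{n\#}[p]\ge\theta_{n\#}[1_{N_n}]$.

\emph{Task 3, for a finite $F\subset\bigcup S_l$.} Apply Lemma \ref{ag} to $j=\mathrm{id}_{N_n}$, $R=0$ and the image of $F$. Put $N_{n+1}=N_n\oplus D_0$ and $\theta_n(a)=(a,\alpha(a))$. Retain the matrix units of $D_0$ and $D_1$ over the first summand, and the approximations given by the lemma. Retain also the matrix units of the second summand and their non-vanishing.

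We check that $B$ has the required properties. Retaining projections for the generators of $M$, together with their relations, gives $\iota:\Z^r\to\K_0(B)$ with $\iota(M)\subset\K_0^+(B)$. A partial isometry witnessing $\iota(g_i)\ge0$ would lift to $N_n$ for large $n$. So no $\iota(g_i)$ is positive.

By Task 1, $a_\infty+\lambda$ is a limit of invertibles in the unitization of $B$, which can be taken self-adjoint if $a$ and $\lambda$ are. Hence $B$ has stable rank one and real rank zero.

Let $p\in B$ be a nonzero projection, and choose $a\in\bigcup S_l$ with $\|a_\infty-p\|<1/10$. Task 2 applies to $a$ at all its sufficiently late stages. By cancellation, the ideal generated by $p$ contains a projection close to the image of $1_{N_n}$ for infinitely many $n$. These projections form an approximate unit. Since $B$ has real rank zero, it is simple.

Now consider Task 3. As matrix units are stable under perturbation, it gives an injective homomorphism $\kappa:D_0\to B$, a homomorphism $\kappa':D_0\to M_l(B)$, and a projection $p\in B$ orthogonal to $\kappa(1)$, with the following property. For each $a\in F$ there are $a'\in pBp$ and $d\in D_0$ such that $a_\infty$ is close to $a'+\kappa(d)$, while $a'\oplus\kappa'(d)$ is close to a fixed finite dimensional algebra with unit $p\oplus\kappa'(1)$.

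Since $B$ is simple, each nonzero projection of $B$ dominates every projection over $B$ after tensoring with $\Oi$. So $\kappa'$ is equivalent to a direct summand of $\kappa$ over $B\otimes\Oi$. Hence the elements $a_\infty\otimes1$, $a\in F$, are close to a finite dimensional subalgebra of $B\otimes\Oi$.

Using $\Oi\cong\Oi^{\otimes\infty}$, we conclude that every finite subset of $B\otimes\Oi$ can be approximated in a subalgebra isomorphic to $D\otimes\Oi$ with $D$ finite dimensional. Thus $B\otimes\Oi$ is nuclear, has torsion free $\K_0$ and zero $\K_1$, and satisfies the UCT by Theorem \ref{LU}. These properties pass to $B$.
\end{proof}

\begin{remark}
The obstruction in Proposition \ref{noniso} uses infinitely many ideals and unbounded perforation. Our results do not decide Conjecture \ref{conj} for simple algebras, or for algebras with weakly unperforated $\K_0$-group.
\end{remark}

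\end{document}
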